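\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\co}{\mathcal O}
\newcommand{\kk}{{\bm k}}
\newcommand{\bw}{{\bm\omega}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Pet}{\mathrm{Pet}}
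\newcommand{\Nm}{\mathrm N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\zz}{\mathfrak z}

\title[Gross--Zagier below the middle dimension]{A Gross--Zagier formula below the middle dimension on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a formula of Gross--Zagier type for arithmetic theta lifts of codimension $r$ on unitary Shimura varieties of dimension $n-1$, where $n>2r$. It applies to non-tempered cusp forms whose standard $L$-function vanishes at a point to the right of the center, and it expresses the derivative at that point as a Beilinson--Bloch height. As an application, we find compact ball quotients of every even dimension $n-1\ge 4$ on which special cycles give elements of infinite order in the Griffiths group in all codimensions strictly between $n/3$ and $2n/3$.
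\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\kk\subset\C$ be an imaginary quadratic field, let $F$ be a totally real field, and put $E=\kk\otimes_\Q F$. We assume throughout that
\begin{equation}\label{field}
\text{every place of $F$ dividing $2\cdot\mathrm{disc}(E)$ splits in $E$.}
\end{equation}
Then $E/F$ is unramified at all finite places, which forces $[F:\Q]$ to be even. One example is $\kk=\Q(\sqrt{-7})$ and $F=\Q(\sqrt{21},\sqrt{29})$.

Write $\A$ for the adeles of $F$, $\eta$ for the quadratic character of $E/F$, and $S$ for the set of rational primes that split in $\kk$. If $\Sigma$ is a set of rational primes, $F_\Sigma$ is the restricted product of the $F_v$ over the places $v\mid\Sigma$. Finally, $n$ is an odd integer and $r$ is a positive integer with
\[
d=n-2r>0.
\]

\subsection{Arithmetic theta lifts of higher genus}

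Let $V$ be a hermitian space over $E$ of signature $(n-1,1)$ at one real place of $F$ and $(n,0)$ at the others, and put $H=\mathrm U(V)$. To a small level $K\subset H(\A_f)$ is attached a projective Shimura variety $X_K$ of dimension $n-1$ over $E$, with Hodge bundle $\bw$. Our levels will be maximal away from $S$.

Let $G_m$ be the quasi-split unitary group $\mathrm U(m,m)$ over $F$. A $K$-invariant Schwartz function $\phi$ on $V(\A_f)^r$ determines Kudla's special cycles $Z(T,\phi)\in\Ch^r_\C(X_K)$. Raum \cite{Raum} has proved that their generating series $Z(g,\phi)$ is a holomorphic modular form of weight $n$ on $G_r$. A cusp form $f$ of that weight therefore has an \emph{arithmetic theta lift}
\[
\Theta(f,\phi)=\langle Z(\cdot,\phi),f\rangle_\Pet\in\Ch^r_\C(X_K).
\]

For $r=1$ and $F=\Q$, Bruinier, Howard, Kudla, Rapoport, and Yang \cite{BHKRY} form such a lift on an integral model, and compute its intersections with CM points. A closer analogue of the Gross--Zagier theorem \cite{GZ} would be a formula for the height of the lift itself, and this calls for a homologically trivial lift.

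The cohomology class of $\Theta(f,\phi)$ is a classical theta lift, whose norm is the value at $s=(d+1)/2$ of the standard $L$-function of $f$. For tempered forms and $d>0$ this value is not expected ever to vanish. For non-tempered forms, such as lifts of Ikeda type \cite{Ikeda}, it can vanish, as is familiar from the work of B\"ocherer and Weissauer on the basis problem. We show that the arithmetic lift then computes the derivative.

\subsection{Derivatives and heights}

Let $\sigma$ be a cuspidal automorphic representation of $G_r(\A)$ generated by a holomorphic form of weight $n$ that is unramified away from $S$. Let $\cA[\sigma]$ be the $\sigma$-isotypic part of the space of such forms, and let $\cS_r$ be the space of Schwartz functions that are standard away from $S$. See \S\ref{ss:forms} for the definitions.

The \emph{exponent} of a character $\xi$ of $F_v^\times$ is the real number $e$ with $|\xi|=|\cdot|^e$. For $v\mid S$ we have $G_r(F_v)\cong\GL_{2r}(F_v)$, and we assume:
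\begin{equation}\label{star}
\begin{minipage}{0.82\textwidth}
if $v\mid S$, no character in the cuspidal support of $\sigma_v$ has as its exponent an integer of absolute value greater than $d/2$.
\end{minipage}
\end{equation}
Half-integral exponents are not restricted. Let $L^\Sigma(s,\sigma)$ be the standard $L$-function of \S\ref{ss:doubling}, with the Euler factors at infinity and above a large finite set $\Sigma\subset S$ removed. Its center is $s=1/2$. By (\ref{star}), its order at $s=(d+1)/2$ does not depend on $\Sigma$.

\begin{bigtheorem}\label{A}
Assume (\ref{star}), and assume that $L^\Sigma(s,\sigma)$ vanishes at $s=(d+1)/2$. Let $f_1,f_2\in\cA[\sigma]$ and $\phi_1,\phi_2\in\cS_r^K$. The classes $\Theta(f_i,\phi_i)$ are homologically trivial, the Beilinson--Bloch height below is defined, and
\[
\big\langle\Theta(f_1,\phi_1),\ \bw^d\cdot\overline{\Theta(f_2,\phi_2)}\big\rangle
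=\frac{C}{\vol(K)}\cdot\frac{d}{ds}L^\Sigma(s,\sigma)\Big|_{s=\frac{d+1}2}\cdot J^\natural(f_1,\phi_1,f_2,\phi_2).
\]
Here $C\ne0$ depends only on $V$ and the Haar measure on $H(\A_f)$. The factor $J^\natural$ is the normalized doubling integral (\ref{factor}), and is not identically zero.
\end{bigtheorem}

\begin{bigtheorem}\label{B}
Assume (\ref{star}), and assume that $L^\Sigma(s,\sigma)$ has a simple zero at $s=(d+1)/2$. There are $K$, $f\in\cA[\sigma]$, and $\phi\in\cS_r^K$ for which the homologically trivial classes
\[
\bw^j\cdot\Theta(f,\phi)\in\Ch^{r+j}_\C(X_K),\qquad 0\le j\le d,
\]
are all nonzero.
\end{bigtheorem}

Both theorems are proved in \S\ref{s:heights}. The typical source of such a zero is a factor
\[
L(s+\tfrac{e-1}2,\pi)\,L(s+\tfrac{e-3}2,\pi)\cdots L(s-\tfrac{e-1}2,\pi)
\]
of $L(s,\sigma)$, with $e>d$ even and $L(1/2,\pi)=0$. If $\pi$ has root number $-1$, Arthur's conjectures place its motive in $H^{2r-1}(X_K)$, which lies below the middle degree. Theorem \ref{B} then provides the cycle required by the Beilinson--Bloch conjecture. This interpretation is not used in the proofs.

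\subsection{Griffiths groups}

The hypotheses of Theorem \ref{B} can be met whenever $2r<n<3r$. In \S\ref{s:griffiths} we construct examples from theta series with harmonic coefficients, and prove the following statement, which has no hypothesis on $L$-functions.

\begin{bigtheorem}\label{C}
Suppose $n\ge5$ is odd. There is a level $K$ with the following property. For every integer $j$ with
\[
n/3<j<2n/3,
\]
some linear combination of special cycles of codimension $j$ on $X_K$ is homologically trivial, and has infinite order modulo algebraic equivalence over $\Qb$.
\end{bigtheorem}

As usual, special cycles include products of special subvarieties with powers of $\bw$. The range of $j$ is essentially the one excluded from the theorem of Bergeron, Millson, and Moeglin \cite{BMM} on the Hodge conjecture for these varieties. Since $X_K$ has even dimension, its middle cohomology plays no part in Theorem \ref{C}.

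\subsection{The case $n=2r$}

When $n=2r$, the analogue of Theorem \ref{A} is the arithmetic inner product formula conjectured by Kudla \cite{Kudla} and Liu \cite{Liu1}. Li and Liu \cite{LL} proved it for tempered forms, under local conditions and a hypothesis on the cohomology of $X_K$. Recent extensions \cite{Chi,Liu2} treat more ramification and other weights, still with $n=2r$. We know of no earlier formula for Beilinson--Bloch heights of arithmetic theta lifts with $n>2r$.

We follow \cite{LL} in combining the doubling method with the arithmetic Siegel--Weil formula of Li and Zhang \cite{LZ}, and in using test functions of regular support, a device that goes back to \cite{YZZ}. Three further ingredients are needed when $n>2r$.
\begin{itemize}
\item The factor $\bw^d$ corresponds to singular Fourier coefficients, which \cite{LZ} does not compute. We pair $\Theta$ with nonsingular cycles of genus $n-r$, and afterwards take a constant term.
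\item Li and Liu control the bad fibers by using that tempered cohomology is concentrated in the middle degree. In \S\ref{s:flat} we use instead an element of the Bernstein center at the bad place itself. This needs no description of the cohomology of $X_K$.
\item That element destroys regular support, so one auxiliary prime $p$ is left uncontrolled. We work modulo $\Qb\cdot\log p$, much as in \cite{Zhang}, and then vary $p$.
\end{itemize}

We have not removed the restrictions (\ref{field}) and (\ref{star}), the parity of $n$, or the condition that $\sigma$ be unramified away from $S$. We prove no upper bound for the ranks of Chow groups.

\section{Theta lifts and the doubling integral}

From \S\ref{ss:local} to the end of \S\ref{s:heights} we assume (\ref{star}). Put $s_0=d/2$.

\subsection{Modular forms and special cycles}\label{ss:forms}

Because $n$ is odd and $E/F$ is unramified, $V$ contains an $\co_E$-lattice $\Lambda$ whose dual is $\mathfrak c^{-1}\Lambda$ for a fractional ideal $\mathfrak c$ of $F$. A \emph{level} is a sufficiently small subgroup $K=\prod K_v$ in which $K_v$ is the stabilizer of $\Lambda_v$ for $v\nmid\Sigma$, and a principal congruence subgroup of this stabilizer for $v\mid\Sigma$. Here $\Sigma\subset S$ is finite.

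Fix the standard additive character of $F\backslash\A$, and a unitary Hecke character $\chi$ of $E$ that extends $\eta$ and is unramified at all finite places. Such a $\chi$ exists because $\A^\times\cap E^\times\widehat\co_E^\times=F^\times\widehat\co_F^\times$. Let $\mathbb V$ be the incoherent hermitian space over $\A_E$ that is positive definite at infinity and agrees with $V$ at all finite places.

The Weil representation $\omega$ of $G_m(\A)$ on $S(\mathbb V^m)$ commutes with the linear action of $H(\A_f)$. The Siegel Levi subgroup acts by
\[
\omega(a)\phi(x)=\chi(\det a)\,|\det a|_E^{n/2}\,\phi(xa).
\]
Put $\cS_m=S(V(F_S)^m)$. We embed it in $S(\mathbb V^m)$ by using the Gaussian at infinity and the characteristic function of $\Lambda_v^m$ at finite places $v\nmid S$. That characteristic function is fixed by a hyperspecial subgroup $\mathcal K_v\subset G_m(F_v)$.

Let $\cA_m$ be the space of holomorphic automorphic forms on $G_m(\A)$ that have the weight of the Gaussian and are fixed by $\mathcal K_v$ for all finite $v\nmid S$. At each $g\in G_m(\A_f)$ such a form has an expansion $\sum_Tc(T,g)q^T$. The forms with algebraic coefficients give a $\Qb$-structure $\cA_m(\Qb)$ that is stable under $G_m(F_S)$ and the Hecke operators. Algebraicity may be tested at one cusp of each connected component \cite[\S\S9--10]{Sh2}.

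\begin{theorem}[{\cite[Theorem A]{Raum}, \cite[Theorem 3.5]{Liu1}}]\label{modular}
For $\phi\in\cS_m^K$, the classes $Z(T,\omega(g)\phi)$ are the coefficients of an element
\[
Z(\cdot,\phi)\in\cA_m\otimes\Ch^m_\C(X_K).
\]
\end{theorem}

Let $Q\subset G_{n-r}$ be the standard parabolic subgroup with Levi factor $G_r\times\mathrm{Res}_{E/F}\GL_d$. The constant term along $Q$, restricted to $G_r$, is the Siegel operator $\cA_{n-r}\to\cA_r$. We write it as $\Psi\mapsto\Psi_Q$. It preserves algebraicity. If we set $\rho\phi(x)=\phi(x,0)$, the definition of the cycles attached to singular matrices gives
\begin{equation}\label{siegel}
Z(\cdot,\phi)_Q=(-\bw)^d\cdot Z(\cdot,\rho\phi)\qquad(\phi\in\cS_{n-r}).
\end{equation}

Let $g\mapsto g^\dagger$ be conjugation by $\mathrm{diag}(1_r,-1_r)$ on $G_r$, and put
\[
f^\dagger(g)=\chi(\det g)\,\overline{f(g^\dagger)}.
\]
This involution of $\cA_r$ conjugates Fourier coefficients, and carries $\sigma$ to a cuspidal representation $\sigma^\dagger$. The relation $\omega(g)\overline\phi=\chi(\det g)\overline{\omega(g^\dagger)\phi}$ shows that
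\begin{equation}\label{conj}
\overline{\Theta(f,\phi)}=\Theta(f^\dagger,\overline\phi).
\end{equation}

Denote by $I_m(s)$ the degenerate principal series of $G_m$, normalized and induced from $\chi|\det|_E^s$. A function $\phi\in S(\mathbb V^m)$ has a Siegel--Weil section $g\mapsto\omega(g)\phi(0)$ in $I_m((n-m)/2)$. We write $\iota:G_a\times G_b\to G_{a+b}$ for the block embedding.

\subsection{Consequences of the condition on exponents}\label{ss:local}

\begin{lemma}\label{multone}
Suppose $v\mid S$. The space of $H(F_v)$-invariant, $G_r(F_v)\times G_r(F_v)$-equivariant maps
\[
S(V_v^{2r})\to\sigma_v\otimes\sigma_v^\dagger
\]
has dimension one. The local doubling integral of a holomorphic section of $I_{2r,v}(s)$ is holomorphic at $s_0$, and the value of this integral at $s_0$ defines a generator $\beta_v$ of the space.
\end{lemma}

\begin{proof}
Since $v$ splits and $n>2r$, the Siegel--Weil map identifies the $H(F_v)$-coinvariants of $S(V_v^{2r})$ with $I_{2r,v}(s_0)$; see \cite{MVW,KS}. The latter consists of sections of a line bundle on the Grassmannian of $2r$-planes in $F_v^{2r}\oplus F_v^{2r}$. The orbits of $\GL_{2r}\times\GL_{2r}$ are indexed by the dimensions $(i,j)$ of the intersections of a plane with the two summands.

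The open orbit contributes a twist of $C_c^\infty(\GL_{2r}(F_v))$, which has a unique map to $\sigma_v\otimes\sigma_v^\dagger$ up to scaling. As a representation of the first factor, the contribution of the orbit $(i,j)$ is induced from $\GL_i\times\GL_{2r-i-j}\times\GL_j$. The outer blocks act by unitary twists of $|\det|^{s_0+i/2}$ and $|\det|^{-s_0-j/2}$. If $(i,j)\neq(0,0)$, each irreducible subquotient therefore has a character of exponent $\pm(d+1)/2$ in its cuspidal support. By (\ref{star}) it is not $\sigma_v$.

Hence a map is determined by its restriction to the open orbit. On sections supported in that orbit the doubling integral is entire, and is not identically zero at $s_0$. If the integral had a pole at $s_0$, its leading coefficient would be a nonzero equivariant map vanishing on the open orbit, which is impossible.
\end{proof}

For $v\mid S$, the coinvariants $(\sigma_v^\vee\otimes S(V_v^r))_{G_r(F_v)}$ form a representation of $H(F_v)\cong\GL_n(F_v)$ of finite length. By \cite{Minguez} it has a unique irreducible quotient $\theta(\sigma_v)$. The cuspidal support of this quotient is that of $(\sigma_v\otimes\chi^{-1})^\vee$, together with
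\begin{equation}\label{string}
|\cdot|^{(d-1)/2},\ |\cdot|^{(d-3)/2},\ \dots,\ |\cdot|^{-(d-1)/2}.
\end{equation}
In particular, $\theta(\sigma_v)$ has no integral exponent of absolute value greater than $d/2$.

Call $f\in\cA[\sigma]$ \emph{algebraic} if $\langle\Psi,f\rangle_\Pet\in\Qb$ for all $\Psi\in\cA_r(\Qb)$.

\begin{lemma}\label{algebraic}
The algebraic forms give a $G_r(F_S)$-stable $\Qb$-structure on $\cA[\sigma]$. If $f$ is algebraic then so is $f^\dagger$.
\end{lemma}

\begin{proof}
A holomorphic form is cuspidal if its constant term vanishes along the parabolic subgroup with Levi factor $G_{r-1}\times\mathrm{Res}_{E/F}\GL_1$. In weight $n$, the group $\A_E^\times$ acts on this constant term through characters of absolute value $|\cdot|_E^{n/2}$. For normalized induction the exponent is $n/2-(2r-1)/2=(d+1)/2$. By (\ref{star}), the finite part of $\sigma$ does not occur in the quotient of $\cA_r$ by the cusp forms.

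At each level, the orthogonal projection onto $\cA[\sigma]$ is therefore the projection onto an isotypic summand that shares no constituent with its complement. Such a projection is defined over $\Qb$, and the first claim follows. The second holds because $\dagger$ is anti-unitary and preserves $\cA_r(\Qb)$.
\end{proof}

\subsection{Regular test functions}

A function on $V_v^n$ is \emph{regular} if it is supported on bases of $V_v$.

\begin{proposition}\label{regular}
Suppose $v\mid S$. There are $\Q$-valued functions $\phi_1\in S(V_v^r)$ and $\phi_2\in S(V_v^{n-r})$, and an element $g\in G_{n-r}(F_v)$, such that $\phi_1\otimes\phi_2$ is regular and
\[
\beta_v\big(\phi_1\otimes\rho(\omega(g)\phi_2)\big)\neq0.
\]
\end{proposition}

\begin{proof}
We drop $v$ from the notation. The square root of the modulus character of $Q$ is $|\det|_E^{n/2}$. Viewed as a function of $g$, the displayed expression thus defines a nonzero $H$-invariant and $G_r\times G_{n-r}$-equivariant map
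\[
\widetilde\beta:S(V^r)\otimes S(V^{n-r})\to\sigma\otimes\widetilde\sigma,\qquad
\widetilde\sigma=\mathrm{Ind}_Q^{G_{n-r}}(\sigma^\dagger\otimes\chi\circ\det).
\]
Unitary induction preserves irreducibility on general linear groups \cite{Bernstein}, so $\widetilde\beta$ is surjective.

Let $N_m\subset G_m$ be the unipotent radical of the Siegel parabolic. As $\sigma^\dagger$ comes from a holomorphic cusp form, its twisted Jacquet module $\sigma^\dagger_{N_r,T'}$ is nonzero for some nonsingular $T'$. Consider the sections in $\widetilde\sigma$ supported in the open orbit of the Siegel parabolic on $Q\backslash G_{n-r}$. Restriction to one $N_{n-r}$-orbit maps them onto the compact induction of $\sigma^\dagger$ from $N_r$ to $N_{n-r}$. Twisted Jacquet functors are exact, so $\widetilde\sigma_{N_{n-r},T}\ne0$ for $T=\mathrm{diag}(T',1_d)$.

The corresponding Jacquet module of $S(V^{n-r})$ is the Schwartz space of the set of tuples with Gram matrix $T$. This set is a single orbit $Hx_2$. Let $U$ be the span of $x_2$, so that $\dim U^\perp=r$. We obtain a nonzero $G_r$-equivariant map from
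\[
\big(S(V^r)\otimes S(Hx_2)\big)_H\cong S(U^r)\otimes R,\qquad R=S\big((U^\perp)^r\big)_{\mathrm U(U^\perp)},
\]
to a sum of copies of $\sigma$.

The module $R$ embeds in a unitary degenerate principal series \cite{MVW}, and so is irreducible. The functions supported on bases of $U^\perp$ have nonzero image $R^\circ\subset R$. Since $g(S(U^r)\otimes R^\circ)=S(U^r)\otimes gR^\circ$, the $G_r$-translates of $S(U^r)\otimes R^\circ$ span $S(U^r)\otimes R$. Our map is therefore nonzero on some characteristic function $\phi_1$ such that $(x_1,x_2)$ is a basis for every $x_1$ in its support.

Let $\phi_2$ be the characteristic function of a small neighborhood of $x_2$. Then $\phi_1\otimes\phi_2$ is regular, and its class in $S(U^r)\otimes R$ is a nonzero multiple of the class of $\phi_1$. Hence $\widetilde\beta(\phi_1\otimes\phi_2)\ne0$.
\end{proof}

\subsection{The doubling integral}\label{ss:doubling}

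Let $\delta\in G_{2r}(F)$ represent the open orbit of $G_r\times G_r$ on the Lagrangian Grassmannian, chosen to have stabilizer $\{(g,g^\dagger)\}$. Let $\Phi_s\in I_{2r}(s)$ be a holomorphic section that is spherical at the finite places $v\nmid S$. For $f_1,f_2\in\cA[\sigma]$ put
\[
J(s,\Phi)=\int_{G_r(\A)}\Phi_s(\delta\,\iota(g,1))\,\overline{\langle gf_1,f_2\rangle}_\Pet\,dg,
\]
continued meromorphically in $s$. Let $L^\Sigma(s,\sigma)$ be the partial $L$-function of the base change of $\sigma$ twisted by $\chi^{-1}$. It is defined by Satake parameters. If all the data are unramified outside $\Sigma$, the doubling method \cite{GPSR,Sh1} gives
\begin{equation}\label{factor}
J(s,\Phi)=L^\Sigma(s+\tfrac12,\sigma)\cdot J^\natural(s,\Phi).
\end{equation}
Up to a nowhere vanishing factor, $J^\natural$ is the product of the local integrals at $\Sigma$ and $\infty$, divided by $\prod_{i=1}^{2r}L^\Sigma(2s+i,\eta^i)$.

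This denominator converges at $s_0$. The archimedean integrals also converge there, because $n>2r$ makes $\sigma_\infty$ a discrete series representation. With Lemma \ref{multone}, this shows that $J^\natural(s,\Phi)$ is holomorphic at $s_0$, and that its value there depends only on $\Phi_{s_0}$.

When $\Phi_{s_0}$ is the Siegel--Weil section of $\phi_1\otimes\overline\phi_2$, we denote this value by $J^\natural(f_1,\phi_1,f_2,\phi_2)$. The archimedean integrand is then a nonzero constant times the squared absolute value of a matrix coefficient of $\sigma_\infty$. By Lemma \ref{multone} again, $J^\natural$ is not identically zero.

From here to the end of \S\ref{s:heights} we assume that $L^\Sigma(s,\sigma)$ vanishes at $s_0+1/2$, and we abbreviate
\[
J'(f_1,\phi_1,f_2,\phi_2)=\frac{d}{ds}L^\Sigma(s,\sigma)\Big|_{s=\frac{d+1}2}\cdot J^\natural(f_1,\phi_1,f_2,\phi_2).
\]
This is the derivative of $J$ at $s_0$, so it is independent of $\Sigma$.

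Each complex fiber of $X_K$ is uniformized by a hermitian space obtained from $\mathbb V$ by a change of signature at one real place. It carries the Kudla--Millson theta series $\theta_{\mathrm{KM}}(g,\phi)$, a closed $(r,r)$-form that is automorphic in $g\in G_r(\A)$ and represents the class of $Z(g,\phi)$; see \cite{KM}.

\begin{proposition}\label{KM}
For $f\in\cA[\sigma]$ and $\phi\in\cS_r$, the form $\langle\theta_{\mathrm{KM}}(\cdot,\phi),f\rangle_\Pet$ is identically zero. In particular, $\Theta(f,\phi)$ is homologically trivial.
\end{proposition}

\begin{proof}
The components of this form are theta lifts of $f$ to the unitary group of an anisotropic space of dimension $n$. By the Siegel--Weil formula \cite{Ichino}, the squared norm of each is a constant times $J(s_0,\Phi)$ for a section $\Phi$ as above. This vanishes by (\ref{factor}).
\end{proof}

\subsection{A constant term}\label{ss:constant}

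Let $\phi_1\in\cS_r$ and $\phi_2\in\cS_{n-r}$. Extend the Siegel--Weil section of $\phi=\phi_1\otimes\phi_2$ to a section $\Phi_s\in I_n(s)$ that is standard for a maximal compact subgroup containing the $\mathcal K_v$. Let $\Eis(g,s,\phi)$ be its Eisenstein series, and let $M(s)$ be the global intertwining operator. Both are holomorphic at $s=0$. Because $\mathbb V$ is incoherent,
\begin{equation}\label{sign}
M(0)\Phi_0=-\Phi_0,
\end{equation}
and so $\Eis(g,0,\phi)=0$; see \cite[\S2]{Liu1}. For $f_1\in\cA[\sigma]$, define functions on $G_{n-r}(\A)$ by
\[
A(g,s)=\big\langle\Eis(\iota(\cdot,g),s,\phi),f_1\big\rangle_\Pet,\qquad A'(g)=\frac{d}{ds}A(g,s)\Big|_{s=0}.
\]

\begin{proposition}\label{constant}
Suppose $A'\in\cA_{n-r}$. Let $g\in G_{n-r}(F_S)$, and put $\phi'=\rho(\omega(g)\phi_2)$. Then every $f_2\in\cA[\sigma]$ satisfies
\[
\langle(gA')_Q,f_2^\dagger\rangle_\Pet=2\,J'(f_1,\phi_1,f_2,\overline{\phi'}).
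\]
\end{proposition}

\begin{proof}
Replace $\Phi_s$ by its right translate by $g$. This is a holomorphic section, and it still satisfies (\ref{sign}). Its restriction to $G_{2r}$ lies in $I_{2r}(s_0+s)$, and at $s=0$ is the Siegel--Weil section of $\phi_1\otimes\phi'$.

By the pullback formula of Garrett and B\"ocherer (see \cite[\S22]{Sh1} for unitary groups), $A(\cdot,s)$ is the Eisenstein series on $G_{n-r}$, relative to $Q$, of the section
\[
A_0(g_2,s)=\int_{G_r(\A)}\Phi_s(\delta\,\iota(g_1,g_2))\,\overline{f_1(g_1)}\,dg_1.
\]
The inducing data are cusp forms on $G_r$ and the character $\chi|\det|_E^s$ of $\GL_d$. A change of variables gives
\[
\langle A_0(\cdot,s)|_{G_r},f_2^\dagger\rangle_\Pet=J(s_0+s,\Phi_s|_{G_{2r}}).
\]

Since the data on $G_r$ are cuspidal, the constant term of $A(\cdot,s)$ along $Q$ is a sum $A_0+\cdots+A_d$; see \cite[II.1.7]{MW}. The term $A_j$ arises by changing the signs of the $j$ largest of the exponents
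\[
s-\tfrac{d-1}2,\ \dots,\ s+\tfrac{d-1}2.
\]
Its central exponent on $\GL_d$, meaning the sum of the resulting exponents, is $(d-2j)s-j(d-j)$. These are distinct for generic $s$. Comparing the two sides of the functional equation of $\Eis$, we see that $A_d$ is the term $A_0$ attached to $M(s)\Phi_s\in I_n(-s)$.

A holomorphic form of weight $n$ has only the central exponent $0$ along $Q$. The terms with $0<j<d$ have nonzero central exponents at $s=0$, so only $A_0$ and $A_d$ contribute to $A'_Q$. The quantity we seek is thus the derivative at $s=0$ of
\begin{multline*}
L^\Sigma(\tfrac{d+1}2+s,\sigma)\,J^\natural(s_0+s,\Phi_s|_{G_{2r}})\\
+L^\Sigma(\tfrac{d+1}2-s,\sigma)\,J^\natural(s_0-s,M(s)\Phi_s|_{G_{2r}}).
\end{multline*}
The $L$-function vanishes at $s=0$. By (\ref{sign}), each summand has derivative $J'(f_1,\phi_1,f_2,\overline{\phi'})$.
\end{proof}

\section{Integral models and flat extensions}\label{s:flat}

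In this section we show that the heights in Theorem \ref{A} are defined.

\subsection{The height pairing}\label{ss:models}

We use the integral models of Rapoport, Smithling, and Zhang \cite{RSZ1,RSZ2}, in the form recalled in \cite[\S\S11, 14]{LZ}, for the CM type of $E$ induced from $\kk$. They parametrize pairs $(A_0,A)$ of polarized abelian schemes with $\co_E$-action and level structure, in which $A_0$ has complex multiplication by $\co_E$. The matching condition needed for Drinfeld level structures holds at every prime of $S$.

Multiplying the form on $V$ by a totally positive element changes neither the Shimura variety nor its special cycles. Above any given rational prime we may therefore take $\Lambda$ to be self-dual.

The moduli stack of the $A_0$ is finite \'etale over $\co_E$. By adding level structure at primes outside $S$, we can fix one $A_0$ over the integers of a finite extension $E'/E$ that is unramified above $S$. The fiber over $A_0$ is a regular projective flat $\co_{E'}$-scheme $\cX_K$ of dimension $n$ with generic fiber $X_K\otimes E'$. It is smooth away from $\Sigma$. As $K$ shrinks at $\Sigma$ the transition maps are finite and flat, and $H(F_\Sigma)$ acts on the tower.

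Arithmetic intersection numbers \cite{GS} on $\cX_K$ will be divided by $[E':E]$ and extended linearly. Cycles on a regular scheme have $\ell$-adic classes by Gabber's purity theorem \cite{Riou}.

\begin{definition}
An arithmetic cycle on $\cX_K$ is \emph{flat} if its curvature form is zero, and its $\ell$-adic class restricts to zero on each geometric closed fiber, for some $\ell$ prime to the characteristic.
\end{definition}

A flat cycle $\widehat z_1$ of codimension $r$ is orthogonal to vertical cycles and to purely archimedean classes. Hence $\widehat z_1\cdot\widehat z_2$ depends only on $\widehat z_1$ and the generic fiber $z_2\in\Ch^{n-r}(X_K\otimes E')$. If $z_2$ also has a flat extension, then
\[
\langle z_1,z_2\rangle=\widehat z_1\cdot\widehat z_2
\]
depends only on $z_1$ and $z_2$. This is the Beilinson--Bloch height \cite[\S4]{Beilinson}.

The product of a flat cycle with any arithmetic class is flat. At a prime of smooth reduction, the condition on the fiber holds for every extension of a homologically trivial cycle.

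\subsection{Frobenius eigenvalues and cuspidal supports}

Let $u$ be a prime of $E'$ above a place $v\mid S$ of $F$. Let $\varpi$ be a uniformizer of $F_v$, let $q$ be the size of its residue field, and let $q^f$ be the norm of $u$. Keep $K^v$ fixed. Let $Y_m$ be the geometric fiber at $u$ of the model with principal level $\varpi^m$ at $v$, and put
\[
H^*(Y_\infty)=\varinjlim_m H^*(Y_m,\Qb_\ell).
\]
This is an admissible representation of $H(F_v)\cong\GL_n(F_v)$. Fix an isomorphism $\Qb_\ell\cong\C$. The next lemma rests on Boyer's observation that the cohomology of a Newton stratum is parabolically induced.

\begin{lemma}\label{frobenius}
Let $\pi$ be an irreducible subquotient of the generalized eigenspace of $H^*(Y_\infty)$ on which the geometric Frobenius at $u$ has eigenvalue $\alpha$. The cuspidal support of $\pi$ contains an unramified character $\xi$ with
\[
\xi(\varpi)^{-f}=\alpha\cdot q^{-f(n-1)/2}.
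\]
\end{lemma}

\begin{proof}
We recall the description of the tower in \cite[III.4, IV.2]{HT}. At one of the two primes of $\kk$ of residue characteristic $\mathrm{char}(u)$, the divisible group of $A_0$ is \'etale. There the divisible group of $A$ is the product of an \'etale group and a one-dimensional $\co_{F_v}$-module $\mathcal G$ of height $n$. The level structure at $v$ is a Drinfeld basis of $\mathcal G[\varpi^m]$.

For $1\le h\le n$, let $Y_m^{(h)}$ be the stratum on which the connected part of $\mathcal G$ has height $h$. It suffices to prove the lemma for each $H_c^*(Y_\infty^{(h)})$. On this stratum the kernel of the level structure on geometric points is a locally constant direct summand of rank $h$. Hence
\[
H^*_c(Y_\infty^{(h)})=\mathrm{ind}_{P_h}^{\GL_n(F_v)}M.
\]
Here the induction is unnormalized, $P_h$ is the stabilizer of $F_v^h$, and $M$ is the cohomology with compact support of the locus where the kernel is the standard summand.

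On that locus the unipotent radical of $P_h$ acts trivially, and the block $\GL_h(F_v)$ acts through the valuation of the determinant. The element $\mathrm{diag}(\varpi^{-1},1,\dots,1)$ divides $\mathcal G$ by the kernel of its $q$-Frobenius.

The $f$-th power of this element is the Frobenius morphism at $u$. To see this, compose the Frobenius isogeny $A\to A^{(q^f)}$ with the inverse of the element of $\co_E$ that gives the Frobenius of $A_0$. The resulting quasi-isogeny respects polarizations and level structures. It is an isomorphism away from $v$, and on $\mathcal G$ it is the Frobenius isogeny up to a unit.

It follows that $\GL_h(F_v)$ acts on the subquotients of the $\alpha$-part of $M$ by characters $\xi_0\circ\det$, with $\xi_0$ unramified and $\xi_0(\varpi)^{-f}=\alpha$. For normalized induction, $\xi_0$ is replaced by $\xi_0|\cdot|^{-(n-h)/2}$. The cuspidal support of the resulting character of $\GL_h(F_v)$ contains $\xi=\xi_0|\cdot|^{-(n-1)/2}$.
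\end{proof}

\subsection{A central Hecke operator}

Fix an even integer $a>0$ divisible by the residue degrees $f$ of all primes $u\mid v$. For an irreducible representation $\pi$ of $\GL_n(F_v)$ put
\[
\zz_v(\pi)=\prod_\xi\ \prod_{e=(d+1)/2}^{(n-1)/2}\big(\xi(\varpi)^a+\xi(\varpi)^{-a}-q^{ae}-q^{-ae}\big),
\]
where $\xi$ runs, with multiplicity, over the unramified characters in the cuspidal support of $\pi$.

This function is regular on the Bernstein variety, so it defines an element $\zz_v$ of the Bernstein center \cite{BD}. It is unchanged on passing to the contragredient. It is also $\mathrm{Aut}(\C)$-equivariant, because $a$ is even. Thus $\zz_v$ acts on smooth representations over $\Q$, including groups of cycles.

By (\ref{star}) and (\ref{string}), we have $\zz_v(\theta(\sigma_v))\neq0$. This has two consequences.
\begin{enumerate}
\item[(i)] The operator $\zz_v$ is surjective on $(\sigma_v^\vee\otimes S(V_v^r))_{G_r(F_v)}$. Otherwise its cokernel would have $\theta(\sigma_v)$ as a quotient.
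\item[(ii)] The map $\beta_v(\phi_1\otimes\zz_v\phi_2)=\beta_v(\zz_v\phi_1\otimes\phi_2)$ is a nonzero multiple of $\beta_v(\phi_1\otimes\phi_2)$. It is a multiple by Lemma \ref{multone}, and it is nonzero by (i).
\end{enumerate}

\begin{proposition}\label{kill}
Fix a level $K$ and a place $v\mid S$. There is a power $t_v$ of $\zz_v$ with the following property. Let $z$ be a cycle on $X_K\otimes E'$, and assume that either
\begin{enumerate}
\item $z$ has codimension $n-r$, or
\item $z$ has codimension $r$ and is homologically trivial.
\end{enumerate}
Then the Zariski closure of $t_vz$ has zero class in every geometric fiber above $v$, and $t_vz$ is homologically trivial.
\end{proposition}

\begin{proof}
Fix $u\mid v$. Base change $\cX_K$ to the strict henselization at $u$, and let $Y$, $X^{\mathrm{nr}}$, and $\overline X$ be its closed, generic, and geometric generic fibers. Zariski closure and the cycle class commute with flat pullback. The class in $H^*(Y)$ of the closure of $z$ is therefore a Hecke-equivariant function of $z$.

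Write $M[j]$ for the generalized eigenspace of Frobenius on $M$ with eigenvalue $q^{fj}$. Call a Hecke module \emph{negligible} if a power of $\zz_v$ kills it. For reasons of weight, $H^*(Y)[j]=0$ unless $0\le j\le n-1$. Lemma \ref{frobenius} therefore shows that
\begin{equation}\label{neg1}
H^*(Y)[j]\text{ is negligible if $j\le r-1$ or $j\ge n-r$.}
\end{equation}
In case (1) the class of the closure lies in $H^*(Y)[n-r]$, and it specializes to the class of $z$ in $H^*(\overline X)$. This proves case (1).

For case (2), purity and duality give $H^i_Y(\cX_K)\cong H^{2n-i}(Y)^\vee(-n)$. As $\zz_v$ is invariant under the contragredient, (\ref{neg1}) implies that
\begin{equation}\label{neg2}
H_Y^*(\cX_K)[j]\text{ is negligible if $j\le r$.}
\end{equation}
Let $I$ be the inertia group. There are exact sequences
\begin{gather*}
H^i_Y(\cX_K)\to H^i(Y)\to H^i(X^{\mathrm{nr}})\to H_Y^{i+1}(\cX_K),\\
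0\to H^{i-1}(\overline X)_I(-1)\to H^i(X^{\mathrm{nr}})\to H^i(\overline X)^I\to0.
\end{gather*}
By (\ref{neg1}) and (\ref{neg2}), they show that $H^*(\overline X)^I[j]$ is negligible for all $j\le r-1$.

The coinvariants $H^*(\overline X)_I$ have a filtration whose graded pieces embed, by powers of the monodromy operator, in the spaces $H^*(\overline X)^I(-e)$ with $e\ge0$. Hence $H^*(\overline X)_I[r-1]$ is negligible as well.

The class of the closure of $z$ lies in $H^{2r}(Y)[r]$. As $z$ is homologically trivial, the image of this class in $H^{2r}(X^{\mathrm{nr}})$ comes from $H^{2r-1}(\overline X)_I[r-1]$. A power of $\zz_v$ therefore moves the class into the image of $H^{2r}_Y(\cX_K)[r]$. By (\ref{neg2}), a further power kills it.
\end{proof}

\begin{corollary}\label{flat}
For $f\in\cA[\sigma]$ and $\phi\in\cS_r^K$, the classes $\Theta(f,\phi)$ and $\bw^d\cdot\Theta(f,\phi)$ have flat extensions. If $f$ is algebraic and $\phi$ is $\Qb$-valued, the extensions can be chosen with coefficients in $\Qb$.
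\end{corollary}

\begin{proof}
The arithmetic theta lift factors through $G_r(F_S)$-coinvariants. By (i), we have $\Theta(f,\phi)=\prod_{v\mid\Sigma}t_v\cdot z$ for some sum $z$ of arithmetic theta lifts of level $K$. Proposition \ref{KM} shows that $z$ is homologically trivial. Represent $z$ by a cycle, apply $\prod t_v$, take the closure, and choose a Green current with zero curvature. The result is flat by Proposition \ref{kill}, and so is its product with any extension of $\bw^d$.

If $f$ and $\phi$ are algebraic, then $\Theta(f,\phi)$ has coefficients in $\Qb$. Since the $t_v$ are rational, we may then replace $z$ by a homologically trivial class with coefficients in $\Qb$.
\end{proof}

\section{Heights and derivatives of $L$-functions}\label{s:heights}

In this section we combine the results above with those of \cite{LZ} to prove Theorems \ref{A} and \ref{B}.

\subsection{The arithmetic Siegel--Weil formula}

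Let $p\in\Sigma$ be a prime that splits completely in $E$. Let $\phi_1\in\cS_r^K$ and $\phi_2\in\cS_{n-r}^K$ be $\Qb$-valued pure tensors that are standard outside $\Sigma$. Assume that $\phi=\phi_1\otimes\phi_2$ is regular at all places above $p$. There are at least two such places.

For a nonsingular $T_i$ and a point $\tau_i$ of the hermitian half-space with imaginary part $y_i$, we extend $Z(T_i,\phi_i)$ to an arithmetic cycle $\widehat Z(T_i,y_i,\phi_i)$ as in \cite{LL}.
\begin{itemize}
\item Above a place of $F$ that splits in $E$, we take the Zariski closure.
\item Above an inert place, we take the derived intersection of Kudla--Rapoport divisors.
\item At infinity, we write $y_i=a\,{}^t\overline a$ and form the star product of Kudla's Green functions for the components of $xa$. We then sum, with the weights given by $\phi_i$, over tuples $x$ with Gram matrix $T_i$; see \cite[\S4]{Liu1}.
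\end{itemize}
The function $\phi_i$ is supported on linearly independent tuples. For singular $T_i$ we thus have $Z(T_i,\phi_i)=0$, and we set $\widehat Z(T_i,y_i,\phi_i)=0$. The curvature forms of the $\widehat Z(T_1,y_1,\phi_1)$ are the Fourier coefficients of $\theta_{\mathrm{KM}}(\tau_1,\phi_1)$.

For nonsingular $T$ of size $n$, let $\widehat\deg_T(y,\phi)$ be the sum of the corresponding local intersection numbers of $n$ special divisors over the inert and archimedean places.

\begin{theorem}[{\cite[\S1.3]{LZ}}]\label{ASW}
There is a constant $c\ne0$, independent of $K$, $T$, and $\phi$, with the following property. Put $c_K=c/\vol(K)$. The coefficient $\Eis'_T(\tau,0,\phi)$ vanishes if $T$ is singular, and otherwise
\[
c_K\cdot\Eis_T'(\tau,0,\phi)=\widehat\deg_T(y,\phi)\cdot q^T.
\]
Both sides vanish unless there is exactly one place at which $\mathbb V$ does not represent $T$.
\end{theorem}

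\begin{remark}
The archimedean part is due to Liu \cite{Liu1} and to Garcia and Sankaran \cite{GaS}. At an inert place we use the self-dual case of \cite[\S13]{LZ}. The identity for a given $T$ involves a derivative at only one place, and we may rescale the form to make $\Lambda$ self-dual at the prime below it. Rescaling conjugates the Eisenstein series by a similitude, which makes our section the standard one at that prime. The fibers over the various $A_0$ contribute equally to the intersection numbers of \cite{LZ}, so fixing $A_0$ affects only the normalization.
\end{remark}

\begin{corollary}\label{product}
There are numbers $e(T_1,T_2)\in\Qb$, independent of $y_1$ and $y_2$, such that the coefficient of $q^{T_1}q^{T_2}$ in $c_K\cdot\Eis'(\iota(\tau_1,\tau_2),0,\phi)$ is
\[
\widehat Z(T_1,y_1,\phi_1)\cdot\widehat Z(T_2,y_2,\phi_2)-e(T_1,T_2)\log p.
\]
\end{corollary}

\begin{proof}
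A matrix $T$ that contributes to Theorem \ref{ASW} is positive definite at some real place. Its diagonal blocks are then nonsingular, so we may assume that $T_1$ and $T_2$ are nonsingular.

Suppose the two cycles meet at a geometric point of characteristic different from $p$. This point carries $n$ elements of $\mathrm{Hom}_{\co_E}(A_0,A)\otimes\Q$, and regularity at $p$ makes them linearly independent. Hence $A$ is $\co_E$-linearly isogenous to $A_0^n$. The signature condition excludes this in characteristic zero and above split places, as in \cite[Lemma 2.21]{KR}.

The cycles are therefore disjoint in the generic fiber, and split places away from $p$ contribute nothing. Derived tensor products and star products are associative, so the inert and archimedean places contribute
\[
\sum_T\widehat\deg_T(\mathrm{diag}(y_1,y_2),\phi),
\]
where $T$ runs over the nonsingular matrices with diagonal blocks $T_1$ and $T_2$. The primes above $p$ contribute an algebraic multiple of $\log p$.
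\end{proof}

\subsection{A preliminary derivative formula}

Keep the notation above, and write $\Sigma=\{p\}\sqcup\Sigma_0$. We impose two further conditions.
\begin{enumerate}
\item[(a)] The set $\Sigma_0$ is not empty, and $\phi_2$ is the image of a $K$-invariant $\Qb$-valued function under $\prod_{v\mid\Sigma_0}t_v$.
\item[(b)] For $(m,i)=(r,1)$ and $(n-r,2)$, there is a compact open subgroup $\mathcal K_i\subset G_m(\A_f)$ that fixes $\phi_i$ and satisfies $G_m(\A_f)=G_m(F)\,G_m(F_{\Sigma_0})\,\mathcal K_i$.
\end{enumerate}
Once the components at $p$ are fixed, (b) holds for all large $\Sigma_0\subset S\smallsetminus\{p\}$. Indeed, by strong approximation $G_m(F)\backslash G_m(\A_f)/\mathcal K_i$ is a quotient of a ray class group of $E$. Each class contains primes of degree one, and these lie above $S$.

Let $f_1\in\cA[\sigma]$ be algebraic, and let $\widehat\Theta$ be a flat extension of $\Theta(f_1,\phi_1)$ with coefficients in $\Qb$. It defines a linear functional on $\Ch^{n-r}_\C(X_K)$. Applying this functional to $Z(\cdot,\phi_2)$, we obtain by Theorem \ref{modular} a form
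\[
h=\widehat\Theta\cdot Z(\cdot,\phi_2)\in\cA_{n-r}.
\]
Let $A'$ be the function of \S\ref{ss:constant}.

\begin{proposition}\label{prelim}
We have $c_KA'-h\in\log p\cdot\cA_{n-r}(\Qb)$.
\end{proposition}

\begin{proof}
Write $\equiv$ for congruence modulo $\Qb\cdot\log p$, and let $A'(T_2,y_2)$ be the coefficient of $q^{T_2}$ in $A'$. We first prove that
\begin{equation}\label{cong}
c_KA'(T_2,y_2)\equiv\widehat\Theta\cdot Z(T_2,\phi_2).
\end{equation}
Both sides vanish if $T_2$ is singular, so assume it is not.

By (a) and Proposition \ref{kill}, the cycle $Z(T_2,\phi_2)$ is homologically trivial. The curvature of its arithmetic extension is thus $dd^c\gamma$ for a smooth form $\gamma$. The arithmetic cycle
\[
\widehat z=\widehat Z(T_2,y_2,\phi_2)-(0,\gamma)
\]
has zero curvature. By the same proposition, it has zero class in every fiber not above $p$.

Let $\mathcal E(g_1)$ be the coefficient of $q^{T_2}$ in $c_K\Eis'(\iota(g_1,\tau_2),0,\phi)$, and put
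\[
\Psi(g_1)=\mathcal E(g_1)-\int\theta_{\mathrm{KM}}(g_1,\phi_1)\wedge\gamma.
\]
The integral is over all complex fibers, normalized as in the arithmetic degree. The function $\Psi$ on $G_r(F)\backslash G_r(\A)/\mathcal K_1$ is smooth and has weight $n$.

For $g\in G_r(F_{\Sigma_0})$, apply Corollary \ref{product} to $\omega(g)\phi_1$. It shows that the coefficient of $q^{T_1}$ in $\Psi$ at $g$ is
\[
\widehat Z(T_1,y_1,\omega(g)\phi_1)\cdot\widehat z-e\log p
\]
with $e\in\Qb$. This is independent of $y_1$, because $\widehat z$ has zero curvature. By (b) and the Koecher principle, $\Psi\in\cA_r$.

On the finite-dimensional space $\cA_r^{\mathcal K_1}$ the functional $\langle\cdot,f_1\rangle_\Pet$ is defined over $\Qb$. By (b), it is a finite sum $\sum a_j\,c(T_j,g_j)$ of Fourier coefficients, with $a_j\in\Qb$ and $g_j\in G_r(F_{\Sigma_0})$. Proposition \ref{KM} shows that the integral in the definition of $\Psi$ is orthogonal to $f_1$. Hence
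\[
c_KA'(T_2,y_2)=\langle\Psi,f_1\rangle_\Pet\equiv\Big(\sum_ja_j\widehat Z(T_j,1,\omega(g_j)\phi_1)\Big)\cdot\widehat z.
\]

By Theorem \ref{modular}, the generic fiber of the sum in parentheses is $\Theta(f_1,\phi_1)$. The sum therefore differs from $\widehat\Theta$ by an archimedean class and a vertical cycle with coefficients in $\Qb$. Only the components above $p$ can pair nontrivially with $\widehat z$. Thus the right hand side is congruent to $\widehat\Theta\cdot\widehat z$, which proves (\ref{cong}).

The same argument applies to $\omega(g)\phi_2$ for $g\in G_{n-r}(F_{\Sigma_0})$. So every Fourier coefficient of $c_KA'-h$ at such a $g$ is a continuous function of $y_2$ with values in the countable set $\Qb\cdot\log p$, and hence is constant. By (b), the function $c_KA'-h$ is holomorphic, and is $\log p$ times a form with algebraic coefficients.
\end{proof}

\subsection{The proofs of Theorems \ref{A} and \ref{B}}

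\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{KM} and Corollary \ref{flat}, only the formula remains to be proved. We prove it with $C=-2c$. Put
\begin{multline*}
\Delta(f_1,\phi_1,f_2,\phi_2)=\vol(K)\big\langle\Theta(f_1,\phi_1),\bw^d\cdot\overline{\Theta(f_2,\phi_2)}\big\rangle\\
+2c\,J'(f_1,\phi_1,f_2,\phi_2).
\end{multline*}
After rescaling the Haar measure, and $c$ with it, we may assume that $\vol(K)$ is rational.

Flat cycles remain flat under pullback. By the projection formula, $\Delta$ is independent of $K$ and is invariant under the diagonal action of $H(F_S)$. It is also invariant under the action of $G_r(F_S)$ on either pair $(f_i,\phi_i)$.

By Lemma \ref{algebraic}, the space $\cA[\sigma]$ is a sum of irreducible $G_r(F_S)$-modules spanned by algebraic forms. We may restrict each $f_i$ to one of them. By Lemma \ref{multone}, the forms with the above invariance then make up a line, spanned by the product $B$ of the local forms given by the $\beta_v$. Coinvariants commute with extension of scalars, so we may scale $B$ to take algebraic values on algebraic data. Write
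\[
\Delta=\lambda B,\qquad\lambda\in\C.
\]

Let $p$ be any prime that splits completely in $E$. We choose test data in the following order.
\begin{itemize}
\item At the places above $p$, choose $\phi_{1,v}$, $\phi_{2,v}$, and $g_v$ by Proposition \ref{regular}. Put $g=(g_v)_{v\mid p}$.
\item Choose a nonempty $\Sigma_0$ such that (b) holds and $\sigma$ is unramified outside $\Sigma=\{p\}\sqcup\Sigma_0$.
\item At $v\mid\Sigma_0$, choose $\Q$-valued functions with $\beta_v(\phi_{1,v}\otimes\rho\phi_{2,v})\ne0$. Use the standard functions outside $\Sigma$.
\item Choose a level $K$ fixing $\phi_1$ and $\phi_2$, and replace $\phi_2$ by $\prod_{v\mid\Sigma_0}t_v\cdot\phi_2$.
\end{itemize}
Put $\phi'=\rho(\omega(g)\phi_2)$. By (ii), the last step multiplies the local forms by nonzero scalars. So there are algebraic $f_1$ and $f_2$ with
\[
B(f_1,\phi_1,f_2,\overline{\phi'})\in\Qb^\times.
\]

Proposition \ref{prelim} applies, and shows in particular that $A'\in\cA_{n-r}$. Translate its conclusion by $g$, apply the Siegel operator, and pair with $f_2^\dagger$. These operations preserve algebraicity. Proposition \ref{constant} computes the contribution of $A'$, while (\ref{siegel}) and (\ref{conj}) compute that of $h$. As $d$ is odd, we find that
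\[
2c_KJ'(f_1,\phi_1,f_2,\overline{\phi'})+\big\langle\Theta(f_1,\phi_1),\bw^d\cdot\overline{\Theta(f_2,\overline{\phi'})}\big\rangle\in\Qb\cdot\log p.
\]
Therefore $\lambda\in\Qb\cdot\log p$.

The number $\lambda$ does not depend on $p$. For distinct primes $p$ and $p'$, the ratio $\log p/\log p'$ is transcendental by the Gelfond--Schneider theorem. Hence $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose data with $J^\natural(f_1,\phi_1,f_2,\phi_2)\ne0$. The height in Theorem \ref{A} is then nonzero, so $\bw^d\cdot\Theta(f_2,\phi_2)\neq0$. The same follows for the lower powers of $\bw$.
\end{proof}

\section{Theta series and Griffiths groups}\label{s:griffiths}

In this section we assume $2r<n<3r$. Put
\[
m=2r-d-1,\qquad\kappa=n-m=2d+1.
\]
Then $m$ is even, and $2\le r\le m<2r$.

\subsection{A Hecke character with a simple zero}

The averaging in the next proof is in the manner of Rohrlich \cite{Rohrlich}.

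\begin{proposition}\label{character}
There is a Hecke character $\mu$ of $E$ that extends $\eta$, is unramified away from $S$, has component $(z/|z|)^{\pm\kappa}$ at each archimedean place, and satisfies
\[
\mathrm{ord}_{s=1/2}L(s,\mu)=1.
\]
\end{proposition}

\begin{proof}
Fix an odd prime $p$ that splits completely in $E$, and a prime $\mathfrak p$ of $F$ above it. The characters that extend $\eta$ are the products of $\chi$ with the characters of
\[
\A_E^\times/\A^\times E^\times\cong E^1\backslash\A_E^1.
\]
The units of norm one are roots of unity. So for any choice of signs there is such a character $\mu_0$ that has the required archimedean components and is unramified outside $\mathfrak p$.

Compute its root number with an additive character of $\A_E$ that is trivial on $E+\A$. A split place of $F$ contributes $1$. At an inert place $\mu_0$ is the unramified quadratic character, whatever the signs. The factor at a real place is negated when the sign there is changed \cite[Proposition 2.1]{GGP}. We choose the signs so that the root number is $-1$.

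Let $C_N$ be the quotient of $\mathrm{Pic}(\co_F+\mathfrak p^N\co_E)$ by the image of $\mathrm{Pic}(\co_F)$. Let $\nu$ run over the characters of $C_N$ that do not factor through $C_{N-1}$. For large $N$, each $\mu=\mu_0\nu$ has conductor $\mathfrak p^N\co_E$ and root number $-1$. Since $L(s,\overline\mu)=L(s,\mu)$, the functional equation gives $L(1/2,\mu)=0$ and
\[
L'(1/2,\mu)=2\sum_{\mathfrak a}\frac{\mu(\mathfrak a)}{\Nm\mathfrak a^{1/2}}\,w\Big(\frac{\Nm\mathfrak a}{R}\Big),\qquad
w(x)=\frac1{2\pi i}\int_{(2)}\gamma(s)x^{-s}\frac{ds}{s^2}.
\]
Here $\mathfrak a$ runs over the integral ideals prime to $\mathfrak p$, the number $R$ is a constant times $p^N$, and $\gamma(s)$ is a fixed quotient of gamma factors with $\gamma(0)=1$. The function $w$ decays rapidly at infinity.

The average of $\nu(\mathfrak a)$ is zero unless $\mathfrak a$ is trivial in $C_{N-1}$. In that case $\mathfrak a=\alpha\mathfrak b\co_E$, with $\mathfrak b$ a fractional ideal of $F$, and
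\[
\alpha/\overline\alpha-1\in\mathfrak p^{N-1}\,\overline{\mathfrak a}^{-1}.
\]
Every conjugate of this element has absolute value at most $2$. If it is nonzero, taking norms gives $\Nm\mathfrak a\gg p^{2N}\gg R^2$. Such ideals contribute $O(1)$ to the average.

The remaining ideals come from $F$, and on these $\mu=\eta$. The average of $L'(1/2,\mu)$ is therefore
\[
\frac{2}{2\pi i}\int_{(2)}\gamma(s)R^sL^{\mathfrak p}(1+2s,\eta)\frac{ds}{s^2}+O(1)=2L^{\mathfrak p}(1,\eta)\log R+O(1),
\]
which is nonzero for large $N$.
\end{proof}

\subsection{A non-tempered cusp form}

Let $W=E^m$ with its standard positive definite hermitian form. It is split at every finite place, so it contains a lattice $\Lambda_W$ with dual $\mathfrak c^{-1}\Lambda_W$. We use the character $\chi\mu^{-1}$ to define the Weil representation of $G_r(\A)$ on $S(W(\A)^r)$.

At each real place let $P(x)$ be the $\kappa$-th power of the top $r\times r$ minor of $x\in M_{m\times r}(\C)$, or its complex conjugate, according to the sign of $\mu$ at that place. This polynomial is pluriharmonic. By \cite{KV}, its product with the Gaussian is a lowest weight vector of scalar weight $m+\kappa=n$. The action of the Siegel Levi subgroup shows that it has the weight used to define $\cA_r$.

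Under $\mathrm U(W)(F\otimes\R)$ these polynomials generate an irreducible representation $\varrho$. At each place its highest weight has exactly $r$ nonzero entries, all of the same sign. The associated theta series lie in $\cA_r$ if we use the characteristic function of $\Lambda_W^r$ away from $S$. They are cuspidal, because the polynomials vanish on tuples with singular Gram matrix.

\begin{lemma}
There are a place $v_1\mid S$ and an automorphic representation $\pi$ of $\mathrm U(W)$ such that $\pi_\infty\cong\varrho$, the component $\pi_{v_1}$ is supercuspidal, and $\pi$ has a vector fixed by the stabilizer of $\Lambda_W$ at every other finite place.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the finite group $\mathrm{Aut}(\Lambda_W)$. If the residue field $\mathbb F_q$ at $v_1$ has large characteristic, then $\Gamma$ embeds in $\GL_m(\mathbb F_q)$ and only the roots of unity of $E$ become scalars. Choose a cuspidal representation $\varrho_1$ of $\GL_m(\mathbb F_q)$ such that these scalars act trivially on $\varrho\otimes\varrho_1$.

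By the Deligne--Lusztig character formula, the trace of $\varrho_1$ at a noncentral semisimple element is $o(\dim\varrho_1)$ as $q\to\infty$. For large $q$, the representation $\varrho\otimes\varrho_1$ thus has a nonzero $\Gamma$-fixed vector, and so occurs in the space of automorphic forms. An irreducible representation of $\GL_m(F_{v_1})$ containing $\varrho_1$ is supercuspidal of depth zero.
\end{proof}

By \cite[Corollaire 5.3]{Labesse}, the contragredient $\pi^\vee$ has a base change $\Pi$ to $\GL_m(\A_E)$ that is compatible with it at split places and at unramified places. The component at $v_1$ makes $\Pi$ cuspidal. By \cite{JS}, its unramified components have exponents of absolute value less than $1/2$. Moreover, the partial $L$-functions of its unitary twists are holomorphic and nonzero on $\mathrm{Re}(s)\ge1$.

\begin{proposition}\label{example}
The theta lift of $\pi$ to $G_r$ contains a representation $\sigma$ that satisfies the hypotheses of Theorem \ref{B}.
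\end{proposition}

\begin{proof}
The representation $\varrho$ does not occur in the Schwartz space on fewer than $r$ copies of $W\otimes\R$. Hence the lifts of $\pi$ to $G_{r'}$ vanish for $r'<r$. Since $m<2r\le2m$, the Rallis inner product formula of \cite[\S11]{GQT} applies. It expresses the inner product of two of our lifts as a nonzero constant times
\[
L^{v_1}(1+d/2,\Pi)
\]
times the local doubling integrals at $v_1$ and at infinity.

The $L$-value is nonzero. The archimedean integrals are over compact groups, and are nonzero by Schur orthogonality. At $v_1$ the argument of Lemma \ref{multone} applies to the supercuspidal representation $\pi_{v_1}$, and shows that the integral is nonzero for suitable data. So the lift contains a nonzero cusp form in $\cA_r$. Let $\sigma$ be an irreducible summand of the representation it generates.

The local components of $\sigma$ are the Howe lifts of those of $\pi$. They are described in \cite{Minguez} at split places, and in \cite[Appendix]{Liu1} at unramified places. If $w$ is a place of $E$ above $v\mid S$, the cuspidal support of $\sigma_v\otimes\chi_w^{-1}$ is that of $\Pi_w\otimes\mu_w^{-1}$, together with
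\begin{equation}\label{mustring}
\mu_w^{-1}|\cdot|^{d/2},\ \mu_w^{-1}|\cdot|^{d/2-1},\ \dots,\ \mu_w^{-1}|\cdot|^{-d/2}.
\end{equation}
As $d$ is odd, the only possible integral exponent is $0$, and (\ref{star}) holds. Furthermore,
\[
L^\Sigma(s,\sigma)=L^\Sigma(s,\Pi\otimes\mu^{-1})\prod_{i=0}^dL^\Sigma(s-\tfrac d2+i,\mu).
\]
At $s=(d+1)/2$ the factor with $i=0$ has a simple zero, and all the other factors are finite and nonzero.
\end{proof}

\subsection{The proof of Theorem \ref{C}}

A flat cycle $\widehat z$ of codimension $r$ assigns a normalized height $\widehat z\cdot z'$ to every cycle $z'$ of codimension $n-r$ over $\Qb$; see \cite{BGS}. This height depends only on the rational equivalence class of $z'$.

\begin{lemma}\label{curve}
Let $D$ be a divisor of degree zero on a smooth projective curve $Y$ over $\Qb$, and let $\Gamma$ be a cycle of dimension $r$ on $Y\times X_K$. If $\Gamma_*H^1(Y,\Q)=0$, then $\widehat z\cdot\Gamma_*D=0$.
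\end{lemma}

\begin{proof}
After enlarging the base field, choose a regular model $\mathcal Y$ of $Y$. For each component of $\Gamma$ that dominates $Y$, choose a regular alteration of its closure in $\mathcal Y\times\cX_K$. Pull $\widehat z$ back to these alterations, push forward to $\mathcal Y$, and add the results with the appropriate rational multiplicities. This gives an arithmetic divisor on $\mathcal Y$ with generic fiber $\Gamma^*z$. It has zero curvature and is orthogonal to vertical divisors.

By the projection formula and the Faltings--Hriljac theorem, $\widehat z\cdot\Gamma_*D$ is a multiple of the N\'eron--Tate pairing of $\Gamma^*z$ with $D$. The transpose of $\Gamma$ kills $H^{2r-1}(X_K)$, so it induces the zero map from the intermediate Jacobian to the Jacobian of $Y$. Hence $\Gamma^*z$ is torsion, and the pairing vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
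Let $r$ be the least integer greater than $n/3$. As $n\ge5$ is odd, we have $2r<n<3r$, and the codimensions in the theorem are $r,\dots,r+d$. Take $\sigma$ from Proposition \ref{example}. By Theorem \ref{A} there are lifts $\Theta_1$ and $\Theta_2$ with
\begin{equation}\label{nonzero}
\langle\Theta_1,\bw^d\cdot\overline{\Theta_2}\rangle\ne0.
\end{equation}
It suffices to show that $z=\bw^d\cdot\Theta_2$ is nonzero modulo algebraic equivalence. The same then holds for each $\bw^j\cdot\Theta_2$ with $j\le d$. These classes are complex linear combinations of homologically trivial rational combinations of special cycles, so the theorem follows.

Let $M\subset H^{2(n-r)-1}(X_K(\C),\Q)$ be the sum of the images of the first cohomology groups of curves over $\Qb$ under algebraic correspondences. It is stable under Hecke operators. Its $\ell$-adic realization is Galois stable, and over some number field it is a quotient of $H^1(A)(1-n+r)$ for an abelian variety $A$.

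Choose a prime $p$ that splits completely in $E'$, and at which $A$ and all our data are unramified. Let $u\mid w\mid v$ be places of $E'$, $E$, and $F$ above it. The spherical Hecke algebra of $H(F_v)$ acts on $z$ through the character of $\theta(\sigma_v)$. We claim that this character does not occur in $M\otimes\C$.

Suppose it does. The Frobenius eigenvalues on $M$ have the form $p^{n-r-1}b$, where $b$ is an algebraic integer of absolute value $p^{1/2}$. By Lemma \ref{frobenius}, the cuspidal support of $\theta(\sigma_v)$ contains a character with
\[
\xi(\varpi)^{-1}=b\cdot p^{(d-1)/2}
\]
for one such $b$. The exponent of $\xi$ is $d/2$. The exponents in (\ref{string}) are integers, and those coming from $\Pi_w$ have absolute value less than $1/2$. So $\xi$ comes from (\ref{mustring}), and
\[
b=\mu_w(\varpi)^{\pm1}p^{1/2}.
\]

Write some power $w^k$ as a principal ideal $(x)$. Then $\mu_w(\varpi)^k$ is a product of terms $(\tau x/|\tau x|)^{\pm\kappa}$, one for each archimedean place $\tau$ of $E$. Since $p$ splits completely, exactly one conjugate of $x$ fails to be a unit for a given $p$-adic valuation of $\Qb$. It follows that the valuations of $\mu_w(\varpi)$ are $\pm\kappa/2$ when that of $p$ is $1$. Both signs occur, by complex conjugation. Thus $b$ has valuation $(1-\kappa)/2=-d$ at some place, although it is an algebraic integer. This proves the claim.

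There is therefore a complex Hecke operator that kills $M$ and fixes $z$. It is a linear combination of rational Hecke operators that kill $M$. If $z$ were algebraically trivial, applying this operator would express $z$ as a linear combination of cycles $\Gamma_*D$ with $\Gamma_*H^1(Y,\Q)=0$. The same would be true of $\overline z$. By Lemma \ref{curve}, this contradicts (\ref{nonzero}).
\end{proof}

\end{document}
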